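\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[Modularity of $ALH$ Gravitational Instantons]{The Modularity Conjecture for $ALH$ Gravitational Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ddb}{i\partial\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
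\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\begin{abstract}
We prove that every $ALH$ gravitational instanton is isometric to a moduli space of inversion-symmetric $SO(3)$ monopoles on a flat three-torus with at most sixteen Dirac singularities. This establishes the $ALH$ case of the Modularity Conjecture.
\end{abstract}
\maketitle

\section{Introduction}

A gravitational instanton is a complete, non-compact hyperK\"ahler four-manifold whose curvature is square integrable. By the work of Sun-Zhang \cite{SZ}, the non-flat ones form six families, called $ALE$, $ALF$, $ALG$, $ALG^*$, $ALH$ and $ALH^*$. Those of type $ALH$ are exponentially asymptotic to a half-cylinder over a flat three-torus. Such metrics were constructed by Tian-Yau \cite{TY} and Hein \cite{Hein} on the complement of a smooth fibre in a rational elliptic surface. Chen-Chen \cite{CC3} showed that every $ALH$ space has this form in some complex structure and proved a Torelli theorem, and Chen-Wei \cite{CW} recently compactified all of the complex structures.

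Gauge theory is a second source of hyperK\"ahler metrics, since the moduli spaces of reductions of the anti-self-duality equations on flat $\R^4$ carry natural $L^2$ metrics. The \emph{Modularity Conjecture}, attributed to Boalch, predicts that every gravitational instanton is a gauge-theoretic moduli space; see \cite{FMSW, FY} for the statement and \cite{Boa} for background. For $ALE$ spaces this is Kronheimer's theorem \cite{Kro2}. For $ALF$ spaces, the monopole constructions of Kronheimer \cite{Kro1} and Cherkis-Kapustin \cite{CK} are matched by the classification results of Minerbe \cite{Min} and Chen-Chen \cite{CC2}. For $ALG$ and $ALG^*$ spaces the conjecture concerns Hitchin moduli spaces, and there has been rapid progress. Fredrickson-Mazzeo-Swoboda-Weiss \cite{FMSW} computed the periods in type $D_4$, and Dimakis-Fredrickson-Yae \cite{DFY} did so in types $E_6,E_7,E_8$. Very recently Cao proved the conjecture for these three exceptional types \cite{Cao1} and for the seven irregular types \cite{Cao2}.

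The two families with less than quadratic volume growth are expected to be related to doubly and triply periodic monopoles, which were studied by Cherkis-Ward \cite{ChW}, Charbonneau-Hurtubise \cite{CH} and Mochizuki \cite{Moc}. To our knowledge the conjecture has remained open for both families. In this paper we prove it for the $ALH$ family. The following is an informal statement, and the precise one is Theorem~\ref{main}.

\begin{thm}
Every $ALH$ gravitational instanton is isometric to a moduli space of $SO(3)$ monopoles on a flat three-torus which are symmetric under $x\mapsto -x$ and have at most eight pairs of Dirac singularities, equipped with its $L^2$ metric.
\end{thm}

The strategy is taken from the proof of the $ALH^*$ Torelli theorem by Collins-Jacob-Lin \cite{CJL}. They compare two hyperK\"ahler manifolds by rotating to a complex structure in which both lie in a rational elliptic surface, identifying the surfaces algebraically, and applying a uniqueness theorem for the complex Monge-Amp\`ere equation. We use this to compare an $ALH$ space $X=Y\setminus D$ with a moduli space. To each point of $X$ we attach a rank two bundle on $Y$. Its restriction to $D$ carries a sequence of eight Hecke modifications, which by Mochizuki's theorem is the scattering data of a monopole on $S^1\times D$. This identifies $X$ with the moduli space as a complex manifold, and a Chern class computation matches the periods. Finally, we prove the uniqueness theorem assuming only completeness, so that no asymptotic analysis of the $L^2$ metric is needed.

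The algebraic step adapts Rains' dictionary between sheaves on rational surfaces and symmetric elliptic difference equations \cite{Rai}. Inversion symmetry was used by Houghton-Sutcliffe \cite{HS} to find the Atiyah-Hitchin manifold inside a moduli space of monopoles on $\R^3$.

In Section~\ref{sec: pre} we recall what is needed about singular monopoles and $ALH$ spaces. In Section~\ref{sec: mod} we prove the uniqueness theorem, construct the monopoles, and deduce the main result.

\section{Previous results}\label{sec: pre}

\subsection{Singular monopoles and their moduli spaces}\label{sec: mon}

Let $T=\R^3/\Gamma$ be a flat torus with oriented Euclidean coordinates $x_1,x_2,x_3$, and let $S\subset T$ be finite. We regard an $SO(3)$-bundle as a $\PP^1$-bundle with round fibres, and use the inner product $\langle\xi,\xi'\rangle=-\mathrm{tr}(\xi\xi')$ on $\mathfrak{su}(2)$. A \emph{monopole} on $T\setminus S$ is a connection $A$ and a section $\Phi$ of the adjoint bundle such that
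\begin{equation}\label{bog}
F_A=*d_A\Phi .
\end{equation}

Near $p\in S$, let $r$ be the distance to $p$ and put $V=1/(2r)$. The Hopf map presents a ball around $p$ as the quotient of a ball in $\R^4$ by a circle. The flat metric upstairs is $V|dx|^2+V^{-1}\theta^2$, where $d\theta=-*dV$. Kronheimer \cite{Kro1} observed that \eqref{bog} is equivalent to the anti-self-duality of the \emph{lift} $\hat A=A+V^{-1}\Phi\,\theta$. The monopole has a \emph{minimal singularity} at $p$ if $\hat A$ extends smoothly across the origin, and the circle acts on the adjoint fibre there with weights $(1,0,-1)$. In this case $|\Phi|=O(r^{-1})$ and $|F_A|=O(r^{-2})$.

Let $\sigma(x)=-x$, and suppose that $S$ is $\sigma$-invariant and contains none of the eight fixed points.

\begin{defn}
A symmetric bundle is an $SO(3)$-bundle $\cP$ over $T\setminus S$ together with the following data:
\begin{enumerate}
\item an involution of $\cP$ covering $\sigma$;
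\item at each $p\in S$, a circle-equivariant extension of the pull-back of $\cP$ across the origin of $\R^4$ with weights $(1,0,-1)$, compatible with the involution;
\item at each fixed point of $\sigma$ where the involution is a half-turn, a choice of one of its two fixed points in the fibre, called the marked point.
\end{enumerate}
\end{defn}

Let $\cA$ be the affine space of pairs $(A,\Phi)$ on $\cP$ with smooth lifts and with $\sigma^*A=A$, $\sigma^*\Phi=-\Phi$. Let $\cG$ be the group of gauge transformations preserving (1)--(3). The moduli space is
\[
\cM(T,S,\cP)=\{(A,\Phi)\in\cA : F_A=*d_A\Phi\}/\cG .
\]
The space $\cA$ has the metric $\int_T|a|^2+|\psi|^2$ and complex structures $I_1,I_2,I_3$, with K\"ahler forms
\begin{equation}\label{forms}
\omega_j\big((a,\psi),(a',\psi')\big)=\int_T dx_j\wedge\langle a\wedge a'\rangle+\int_T\big(\langle\psi,a'_j\rangle-\langle\psi',a_j\rangle\big)\,d\mathrm{vol}.
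\end{equation}
The three components of \eqref{bog} are the moment maps for $\cG$.

The deformation theory is due to Kronheimer \cite{Kro1} and Pauly \cite{Pau}, and we recall how it applies here. Define H\"older norms using the lifts near $S$. The infinitesimal action $\mathbf d\xi=(d_A\xi,[\Phi,\xi])$ lifts to $d_{\hat A}$, and $V^{-1}$ times the linearization of \eqref{bog} lifts to $d^+_{\hat A}$. The metric and the forms \eqref{forms} lift to their usual four-dimensional versions. Local elliptic estimates therefore patch together as on a closed manifold. In particular, if the stabilizer is finite, then $\mathbf d^*\mathbf d$, weighted by $V^{-1}$ near $S$, is an isomorphism $C^{k+2,\alpha}\to C^{k,\alpha}$ on $\sigma$-invariant sections. The linearized moment maps are $\pm\mathbf d^*I_j$. At a monopole the images of $\mathbf d,I_1\mathbf d,I_2\mathbf d,I_3\mathbf d$ are mutually orthogonal, so the linearization of \eqref{bog} is onto. The hyperK\"ahler quotient construction \cite{HKLR} now gives the following.

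\begin{prop}\label{HK}
If $\cG$ acts freely on the monopoles in $\cA$, then $\cM(T,S,\cP)$ is a smooth hyperK\"ahler manifold with triple induced by \eqref{forms}. In the complex structure $I_3$, its tangent space is the kernel of the linearization of the first two moment maps, modulo the image of $\mathbf d$ and $I_3\mathbf d$.
\end{prop}

\subsection{Mini-holomorphic bundles}

Let $D$ be an elliptic curve with flat coordinate $w$, and let $T=(\R/\Z)\times D$ with coordinates $(t,w)$. For $\lambda>0$, $b\in\C$ and $c\in\C^*$, define a flat metric on $T$ by
\begin{equation}\label{metric}
dx_1+i\,dx_2=c\,dw,\qquad dx_3=\lambda\,dt+\Re(b\,dw).
\end{equation}
A bundle is \emph{mini-holomorphic} if its transition functions are locally independent of $t$ and holomorphic in $w$. This notion does not depend on $(\lambda,b,c)$. The first two components of \eqref{bog} say that $\nabla_1+i\nabla_2$ and $\nabla_3-i\Phi$ commute, so a monopole defines a mini-holomorphic $\PP^1$-bundle. Conversely, a mini-holomorphic $\PP^1$-bundle with a reduction to $SO(3)$ has a \emph{Chern pair} $(A,\Phi)$ solving these two equations.

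The bundle has a \emph{minimal singularity} at $(t_0,w_0)$ if transport from $t_0-\epsilon$ to $t_0+\epsilon$ is $\mathrm{diag}(w-w_0,1)$ in suitable local frames. Equivalently, its pull-back under the Hopf map, which is holomorphic, extends across the origin with weights $(1,0,-1)$. The lift of a Chern pair is the Chern connection of this pull-back \cite{CH, MY}. Isomorphisms extend across the origin by Hartogs' theorem.

For a line subbundle $N$ of a rank two bundle $U$ on $D$, put $\mu(N)=\deg N-\frac12\deg U$. This depends only on the corresponding section of $\PP(U)$. If $\ell$ is a mini-holomorphic section of a $\PP^1$-bundle over $T\setminus S$, with restrictions $\ell_t$ to the slices $\{t\}\times D$, we set
\[
\deg\ell=\int_0^1\mu(\ell_t)\,dt .
\]
The bundle is \emph{stable} if $\deg\ell<0$ for every $\ell$.

\begin{thm}[Mochizuki \cite{Moc}; see also \cite{CH}]\label{KH}
Give $T$ any of the metrics \eqref{metric}, and consider a mini-holomorphic $\PP^1$-bundle on $T\setminus S$ with minimal singularities.
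\begin{enumerate}
\item If it comes from a monopole with minimal singularities, then $\deg\ell\leq0$ for every $\ell$.
\item If it is stable, then it has a unique reduction to $SO(3)$ whose Chern pair is a monopole with minimal singularities.
\end{enumerate}
\end{thm}

\begin{rk}
The result in \cite{Moc} concerns vector bundles, and allows a central twisting term in the equations. Theorem~\ref{KH} is its projectivization in rank two, since every $SO(3)$-bundle on $T\setminus S$ lifts to $U(2)$. The analytic degree of $\ell$ is a positive multiple of $\int iF\wedge dx_3$, where $(F,\Phi)$ are the curvature and Higgs field of the conormal bundle of $\ell$. The form $F\wedge dw$ is a constant multiple of $(\partial_1+i\partial_2)\Phi\,d\mathrm{vol}$ and $\Phi=O(r^{-1})$, so $\int F\wedge dw=0$. Hence the analytic degree is a positive multiple of $\deg\ell$ for every $b$.
\end{rk}

\subsection{Compactification of $ALH$ gravitational instantons}

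We write a hyperK\"ahler structure as $(\omega,\Omega)$, where $\omega$ is K\"ahler, $\Omega$ is holomorphic and $2\omega^2=\Omega\wedge\bar\Omega$. A rational elliptic surface is the blow-up of $\PP^2$ at the base points of a pencil of cubics with smooth general member.

\begin{thm}\cite[Theorems 1.2 and 1.3]{CC3}\label{cpt}
After a hyperK\"ahler rotation, every $ALH$ gravitational instanton is biholomorphic to $Y\setminus D$, where $Y$ is a rational elliptic surface and $D$ is a smooth fibre.
\end{thm}

\section{The Modularity Theorem}\label{sec: mod}

Throughout this section $X=Y\setminus D$ is as in Theorem~\ref{cpt}. We write $u:X\to\C$ for the elliptic fibration, $C_u$ for its fibres, and $F=-K_Y$ for their class. Fix a holomorphic volume form $\Omega_0$ on $X$ with a simple pole along $D$. Its residue is nonzero, so $[\Omega_0]\neq0$.

\subsection{A uniqueness theorem for complete Ricci-flat metrics}

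Write $\Omega_0=du\wedge\eta_u$, where $\eta_u$ is a holomorphic one-form on the smooth fibre $C_u$. As $u\to\infty$, the forms $u\eta_u$ converge to a nonzero form on $D$. Hence the flat metrics $\nu_u=i|u|^2\eta_u\wedge\bar\eta_u$ converge to a flat metric on $D$.

\begin{lem}\label{growth}
Let $(\omega,\Omega)$ be a complete hyperK\"ahler structure on the complex surface $X$. Then $\Omega$ is a constant multiple of $\Omega_0$, and $\omega|_{C_u}\leq C(\log|u|)^2\nu_u$ for large $|u|$.
\end{lem}

\begin{proof}
We have $\Omega=g(u)\Omega_0$ for a nowhere vanishing entire function $g$. Comparing $i\,du\wedge d\bar u\wedge\omega$ with $2\omega^2=\Omega\wedge\bar\Omega$ gives
\[
\omega|_{C_u}=C_0\,|g(u)|^2\,\big|d\log|u|\big|_\omega^2\,\nu_u
\]
for a universal constant $C_0$. The function $\log|u|$ is positive and harmonic on $\{|u|>1\}$. By completeness, this set contains the unit ball around any point where $|u|$ is large. Since $\omega$ is Ricci-flat, the Cheng-Yau gradient estimate \cite{CY} gives $|d\log|u||_\omega\leq C\log|u|$ at such points. The area of $C_u$ is independent of $u$, so integrating over $C_u$ shows that $|g|^{-1}\leq C\log|u|$. Thus $g$ is constant, and the bound follows.
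\end{proof}

The next result plays the role of the uniqueness theorem of \cite{CJL2} in the argument of \cite{CJL}. The use of a fibrewise translation in its first step follows \cite{Hein, CC3, CJL2}.

\begin{thm}\label{unique}
Let $(\omega,\Omega)$ and $(\omega',\Omega')$ be complete hyperK\"ahler structures on the complex surface $X$ with $[\omega']=[\omega]$ and $[\Omega']=[\Omega]$ in de Rham cohomology. Then there is a biholomorphism $\Psi$ of $X$ such that $\Psi^*\omega'=\omega$ and $\Psi^*\Omega'=\Omega$.
\end{thm}

\begin{proof}
Lemma~\ref{growth} gives $\Omega'=\Omega$. By the Leray spectral sequence and relative duality, $\alpha\mapsto\int_{C_u}\eta_u\wedge\alpha$ identifies $H^1(X,\cO_X)$ with the space of entire functions. Write $\omega'-\omega=d\gamma$ with $\gamma$ real, and let $g$ be the entire function corresponding to $[\gamma^{0,1}]$.

Let $\zeta$ be the holomorphic vector field with $\zeta\lrcorner\,\Omega_0=-du$, so that $\eta_u(\zeta)=1$. For an entire function $h$, the flow $\Psi_s$ of $h(u)\zeta$ is complete, preserves $\Omega_0$, and translates each smooth fibre. By Cartan's formula $\Psi_1^*\omega'-\omega=d\gamma_h$, where $\gamma_h$ is real and
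\[
\gamma_h^{0,1}=\gamma^{0,1}+h\int_0^1\Psi_s^*(\zeta\lrcorner\,\omega')\,ds .
\]
This class corresponds to the function $g+h\int_F\omega'$, which vanishes for a suitable $h$. After replacing $\omega'$ by $\Psi_1^*\omega'$, we may therefore assume that $\omega'=\omega+\ddb\phi$ with $\phi$ real.

Put $\chi=\omega+\omega'$. The volume forms agree, so $\ddb\phi\wedge\chi=0$. Since $u$ is proper, the push-forward $u_*(\phi\chi)$ is a harmonic distribution on $\C$. Subtracting a harmonic function of $u$ from $\phi$, we may assume that $\int_{C_u}\phi\chi=0$ on every smooth fibre. In particular $\phi$ vanishes somewhere on each of them.

By Lemma~\ref{growth}, the $\nu_u$-Laplacian of $\phi|_{C_u}$ is the difference of two nonnegative functions with fixed integral, both bounded by $\Lambda=C(\log|u|)^2$. The Green's functions of the metrics $\nu_u$ are bounded in absolute value by $C(1+|\log\mathrm{dist}|)$. Splitting Green's formula at distance $\Lambda^{-1}$ gives
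\[
\sup_{C_u}|\phi|\leq C(1+\log\Lambda)\leq C\log\log|u|
\]
for large $|u|$. On the other hand,
\[
\ddb\,u_*(\phi^2\chi)=2\,u_*(i\partial\phi\wedge\bar\partial\phi\wedge\chi)\geq0 .
\]
So $u_*(\phi^2\chi)$ is subharmonic on $\C$ and grows like $o(\log|u|)$. It is therefore constant, and $d\phi=0$.
\end{proof}

\subsection{The position of the singularities}

Now fix the $ALH$ structure $(\omega,\Omega)$ on $X$. The sequence $H^2(Y,\R)\to H^2(X,\R)\to H^1(D,\R)$ is exact, and the residues of the real and imaginary parts of $\Omega$ span $H^1(D,\R)$. Hence
\begin{equation}\label{class}
[\omega]=a_0B|_X+\Re(b_0[\Omega]),\qquad B\in H^2(Y,\R),\quad B\cdot F=1,
\end{equation}
with $a_0>0$ and $b_0\in\C$. The class $B$ is positive on every component of every fibre. In particular,
\begin{equation}\label{pos}
0<B\cdot Z<1\quad\text{if $Z$ is a divisor with $0<Z<C_u$ for some $u$.}
\end{equation}

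Consider a sequence of point blow-ups $Y=Y_8\to\dots\to Y_0$, where $Y_0$ is a Hirzebruch surface. We denote the ruling of each $Y_i$ by $\rho$, and its fibre class by $f$. Let $E_i\subset Y_i$ be the exceptional curve and $e_i$ its total transform. Since $D$ is anticanonical, it embeds in each $Y_i$, and the $i$-th centre is a point $w_i\in D$. The map $q=\rho|_D$ has degree two. We take a ramification point as the origin of $D$, so that $q(-w)=q(w)$. Put
\[
\epsilon_i=\tfrac12f-e_i,\qquad\beta_i=B\cdot\epsilon_i .
\]
The $\epsilon_i$ are orthogonal to $F$ and $f$, and $\epsilon_i\cdot\epsilon_j=-\delta_{ij}$. Therefore
\begin{equation}\label{B}
B\equiv\tfrac12f-\sum_{i=1}^8\beta_i\epsilon_i\pmod{\R F}.
\end{equation}
The following reduction by the affine Weyl group is standard; compare \cite{Rai}.

\begin{lem}\label{marking}
The sequence of blow-ups can be chosen so that
\[
0\leq\beta_1\leq\dots\leq\beta_8,\qquad\beta_3+\dots+\beta_8\leq1 .
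\]
\end{lem}

\begin{proof}
We can always make an elementary transformation at the first centre, replacing $e_1$ by $f-e_1$. Since $Y$ has no curve of square less than $-2$, we may thus start with $Y_0=\mathbb F_0$ or $\mathbb F_2$. Let $s$ be the class on $Y_0$ with $s^2=0$ and $s\cdot f=1$. Then
\[
s-f,\quad f-e_1-e_2,\quad e_1-e_2,\quad\dots,\quad e_7-e_8
\]
are the simple roots of an affine root system of type $E_8$ with null root $F$.

If $B$ is negative on a simple root, that root is not effective, and reflecting in it gives another sequence of blow-ups. Indeed, for $s-f$ we have $Y_0=\mathbb F_0$ and we exchange the rulings. For $e_i-e_{i+1}$ we exchange two blow-ups with distinct centres. For $f-e_1-e_2$ we exchange the first two blow-ups, with an elementary transformation before and after.

Each reflection lowers the number of positive roots on which $B$ is negative, and this number is finite because $B\cdot F>0$. So we may assume that $B$ is nonnegative on the simple roots. By \eqref{B} this says that $\sum\beta_i\leq1$ and $|\beta_1|\leq\beta_2\leq\dots\leq\beta_8$. If $\beta_1<0$, a last elementary transformation changes its sign.
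\end{proof}

Fix such a sequence, and any divisor $s$ on $Y_0$ with $s\cdot f=1$. Define
\[
T=(\R/\Z)\times D,\qquad p_i=(\beta_i,w_i),\qquad S=\{\pm p_i : p_i\neq-p_i\}.
\]

\begin{lem}\label{distinct}
We have $p_i\neq\pm p_j$ for $i<j$. Some fixed point of $\sigma$ is different from all the $p_i$.
\end{lem}

\begin{proof}
If $p_i=p_j$, put $R=e_i-e_j$. If $p_i=-p_j$, put $R=f-e_i-e_j$. In both cases $R$ is effective, $R^2=-2$, $R\cdot F=0$ and $B\cdot R\in\Z$. So $R$ is supported in fibres of $u$. Modulo $F$, the fibre components span an orthogonal sum of root lattices, one for each reducible fibre. Hence $R\equiv Z$ modulo $\Z F$ with $0<Z<C_u$ for some $u$, contradicting \eqref{pos}. For the second claim, at most two of the $\beta_i$ equal $\frac12$, while four fixed points lie on the slice $t=\frac12$.
\end{proof}

\subsection{Chains of Hecke modifications}

We refer to \cite{Fr} for elementary modifications and the Serre construction.

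\begin{defn}
A chain consists of rank two bundles $W,W'$ on $\PP^1$ with $\deg W=-1$, and a sequence of rank two bundles on $D$,
\[
q^*W'\otimes\cO(-s)|_D=U_0\subset U_1\subset\dots\subset U_8=q^*W,\qquad U_i/U_{i-1}\cong\cO_{w_i}.
\]
A subchain is a pair of line subbundles $N\subset W$, $N'\subset W'$ such that $q^*N'(-s)\subset q^*N$. Writing $\mu_i$ for the value of $\mu$ on $q^*N\cap U_i\subset U_i$, its degree is
\[
d(N)=\tfrac12\mu_8-\sum_{i=1}^8\beta_i(\mu_i-\mu_{i-1}).
\]
\end{defn}

\begin{lem}\label{bundle}
Giving a chain is equivalent to giving a rank two bundle $\cK$ on $Y$ with $c_1(\cK)=K_Y-f$ and $R\rho_*\cK=0$, a bundle $W$ on $\PP^1$, and an isomorphism $\cK|_D\cong q^*W$.
\end{lem}

\begin{proof}
In both directions we construct bundles $\cK_i$ on $Y_i$ with $\cK_8=\cK$, $\cK_0=\rho^*W'(-s)$ and $\cK_i|_D=U_i$. Omitting pull-backs, they are related by exact sequences
\begin{equation}\label{step}
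0\to\cK_{i-1}\to\cK_i\to\cO_{E_i}(-1)\to0 .
\end{equation}

Given a chain, let $l_i$ be the kernel of $U_{i-1}|_{w_i}\to U_i|_{w_i}$. Let $\cK_i\subset\cK_{i-1}(E_i)$ consist of the sections whose polar part along $E_i$ lies in $l_i$. Then \eqref{step} holds, so $R\rho_*\cK=0$. The class $c_1(\cK)-K_Y$ is a multiple of $f$, and it equals $-f$ because $\deg\cK|_D=-2$.

Conversely, suppose that $c_1(\cK_i)=K_{Y_i}-f$ and $R\rho_*\cK_i=0$. The fibres of $\rho$ are curves, so $H^1$ of the restriction of $\cK_i$ to any fibre component vanishes. All summands of this restriction therefore have degree at least $-1$. For $i>0$ this forces $\cK_i|_{E_i}\cong\cO\oplus\cO(-1)$. The kernel of $\cK_i\to\cO_{E_i}(-1)$ is trivial on $E_i$, so it descends to a bundle $\cK_{i-1}$ with the same two properties. For $i=0$, the restriction to every fibre is $\cO(-1)^{\oplus2}$, so $\cK_0=\rho^*W'(-s)$ for some $W'$. The two constructions are inverse to each other.
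\end{proof}

The splitting types in this proof are constant, so the passage from bundles to chains also works in holomorphic families.

Let $x\in X$, with ideal sheaf $I_x\subset\cO_Y$. Since $\cO_Y(-f)$ has no cohomology, there is a unique non-split extension
\begin{equation}\label{serre}
0\to K_Y\to\cK_x\to I_x(-f)\to0
\end{equation}
up to scale, and $\cK_x$ is locally free. The only nonzero direct images of the outer terms are $\rho_*I_x(-f)=\cO(-2)$ and $R^1\rho_*K_Y=\cO(-2)$. On $H^1(\PP^1,\cdot)$, the connecting map between them is the Serre duality pairing with the extension class. It is therefore an isomorphism, and $R\rho_*\cK_x=0$.

The bundle $K_Y|_D$ is trivial and $H^1(D,\cO(f))=0$, so $\cK_x|_D\cong q^*(\cO\oplus\cO(-1))$. Every automorphism of this bundle is pulled back from $\PP^1$. Thus $x$ determines a chain, which we call the \emph{chain of $x$}.

\begin{prop}\label{classify}
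The chains of distinct points of $X$ are not isomorphic, and their only automorphisms are scalars. For any chain, the following are equivalent:
\begin{enumerate}
\item it is the chain of a point of $X$;
\item $d(N)<0$ for every subchain;
\item $d(N)\leq0$ for every subchain.
\end{enumerate}
\end{prop}

\begin{proof}
The class $F-f$ is negative on the nef class $F$, so it is not effective. Hence the map $K_Y\to\cK_x$ is unique up to scale, and $x$ is its zero. Every endomorphism of $\cK_x$ preserves \eqref{serre}. It is scalar because the sequence does not split and $H^0(K_Y+f)=0$.

Now take any chain, with bundle $\cK$. By Serre duality and $R\rho_*\cK=0$, all the groups $\mathrm{Ext}^k(\cK,\rho^*W(-D))$ vanish. So the isomorphism $\cK|_D\cong q^*W$ extends uniquely to a map
\[
\kappa:\cK\to\rho^*W .
\]
Its determinant is an anticanonical section with no zero on $D$, so it cuts out a fibre $C_u$.

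Given a subchain, let $\cN_i\subset\cK_i$ be the saturation of $\rho^*N'(-s)$. Inductively, $\cN_i$ is a subbundle. It equals $\cN_{i-1}(E_i)$ if $l_i$ is the fibre of $\cN_{i-1}$ at $w_i$, and it equals $\cN_{i-1}$ otherwise. The map $\cN_8\to\rho^*(W/N)$ is a section of a line bundle of degree one on the fibres of $\rho$. It vanishes on the bisection $D$, so it is zero. Thus $\kappa$ is triangular, and the zero divisor $Z$ of $\cN_8\to\rho^*N$ satisfies $Z\leq C_u$. Since $Z\cdot f=1$, we have $0<Z<C_u$. Moreover $\mu_8=2\deg N+1$ and $\mu_i-\mu_{i-1}=Z\cdot e_i-\frac12=-Z\cdot\epsilon_i$. By \eqref{B},
\[
d(N)=\deg N+1-B\cdot Z .
\]
In view of \eqref{pos}, $d(N)$ is negative if $\deg N<0$ and positive if $\deg N\geq0$. This proves the equivalence of (2) and (3).

Write $W=\cO(n)\oplus\cO(-1-n)$ with $n\geq0$. The only subbundle of nonnegative degree is $\cO(n)$. Consider the invertible sheaf $\mathcal L=\kappa^{-1}(\rho^*\cO(n))\subset\cK$. On a general fibre of $\rho$ we have $\cK\cong\cO(-1)^{\oplus2}$. Hence $\mathcal L\cdot f\leq-1$, with equality exactly when $\cO(n)$ belongs to a subchain. So (2) is equivalent to $\mathcal L\cdot f\leq-2$.

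Since $\cK(-nf)$ has no cohomology, the inclusion $q^*\cO(n)\subset\cK|_D$ extends to a map $\tau:K_Y(nf)\to\cK$. Its image lies in $\mathcal L$, because $F-(2n+1)f$ is not effective. Thus $\mathcal L=K_Y(nf+Z')$, where $Z'\geq0$ is the divisorial part of the zero locus of $\tau$, and is disjoint from $D$. Condition (2) now says that $Z'\cdot f=0$. This holds for the chain of a point, where $Z'=0$.

Conversely, suppose that $Z'\cdot f=0$. Riemann-Roch and $\chi(\cK)=0$ give $c_2(\cK)=3$. The number of zeros of $\mathcal L\to\cK$ is therefore
\[
0\leq c_2(\cK\otimes\mathcal L^{-1})=1-2n+(Z')^2 .
\]
As $Z'$ lies in fibres of $u$, its square is even and nonpositive. Hence $n=0$ and $(Z')^2=0$. Then $Z'$ is a sum of whole fibres, and $Z'\cdot f=0$ forces $Z'=0$. So $\tau$ has a single simple zero $x\in X$, and $\cK\cong\cK_x$.
\end{proof}

Let $\Delta\subset X\times Y$ be the graph of the inclusion. The extension groups in \eqref{serre} form the line bundle $\cO(f)|_X$, so there is a universal extension on $X\times Y$,
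\begin{equation}\label{univ}
0\to\cO_X(-f)\boxtimes K_Y\to\mathbb K\to I_\Delta\otimes\cO_Y(-f)\to0 .
\end{equation}
It gives a holomorphic family of chains $\mathbb U_0\subset\dots\subset\mathbb U_8$ on $X\times D$. For a rank two bundle $\mathbb U$ on $X\times D$, let
\[
\delta(\mathbb U)=\int_D\Big(c_2(\mathbb U)-\tfrac14c_1(\mathbb U)^2\Big)\in H^2(X,\R).
\]

\begin{lem}\label{chern}
We have $\delta(\mathbb U_8)=f$ and $\delta(\mathbb U_i)-\delta(\mathbb U_{i-1})=\epsilon_i$.
\end{lem}

\begin{proof}
By \eqref{univ}, the Chern roots of $\mathbb U_8$ are $-f\in H^2(X)$ and $-2[\mathrm{pt}]\in H^2(D)$. This gives the first formula.

In the family, the quotient in \eqref{step} is $Q_i\boxtimes\cO_{E_i}(-1)$ for a line bundle $Q_i$ on $X$. We compute $c_1$ of the derived push-forward of $\mathbb K\otimes\cO_Y(e_i)$ to $X$ in two ways. Using \eqref{step}, the term $\cK_0$ contributes nothing and $\chi(\cO_{e_j}(e_j+e_i))=-\delta_{ij}$, so the answer is $-c_1(Q_i)$. Using \eqref{univ} and $\chi(K_Y+e_i)=0$, only $\cO_\Delta$ contributes, and the answer is $f-e_i$. Thus $c_1(Q_i)=e_i-f$.

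Now $\mathbb U_i/\mathbb U_{i-1}\cong Q_i\boxtimes\cO_{w_i}$ and $c_2-\frac14c_1^2=\frac14c_1^2-\mathrm{ch}_2$. Therefore $\delta(\mathbb U_i)-\delta(\mathbb U_{i-1})=-\frac12f-c_1(Q_i)=\epsilon_i$.
\end{proof}

\subsection{From chains to monopoles}

We spread a chain over the fundamental domain $H=[0,\frac12]\times D$ of $\sigma$, making the $i$-th modification at height $\beta_i$. By Lemma~\ref{marking}, only $\beta_8$ can exceed $\frac12$. Put $\hat U_i=U_i$ and $\hat p_i=p_i$, with one exception. If $\beta_8>\frac12$, let $W^-$ be the kernel of the map $W\to W|_{q(w_8)}\to U_8/U_7$, and put
\[
\hat U_8=q^*W^-\subset U_7,\qquad\hat p_8=-p_8=(1-\beta_8,-w_8).
\]
This inclusion is an elementary modification at $-w_8$. Its kernel in the fibre is the line which defines $W^-\subset W$, so the $\hat U_i$ carry the same information as the chain.

Write $\hat p_i=(h_i,\hat w_i)$, so that $0=h_0\leq h_1\leq\dots\leq h_8\leq h_9=\frac12$. Given elements $m_0,\dots,m_8$ of a vector space, put $\hat m_i=m_i$, except that $\hat m_8=2m_7-m_8$ if $\beta_8>\frac12$. In both cases summation by parts gives
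\begin{equation}\label{sum}
\sum_{i=0}^8(h_{i+1}-h_i)\,\hat m_i=\tfrac12m_8-\sum_{i=1}^8\beta_i(m_i-m_{i-1}).
\end{equation}
The passage from $U_8$ to $q^*W^-$ consists of two modifications along the same line, the first of which gives $U_7$. So if $m_i=\mu_i$ or $m_i=\delta(\mathbb U_i)$, then $\hat m_i$ is the corresponding invariant of $\hat U_i$.

On the slab $h_i\leq t\leq h_{i+1}$, which may have thickness zero, take the pull-back of $\PP(\hat U_i)$. Glue consecutive slabs by the given inclusions, which are isomorphisms away from the $\hat p_i$. The bundles $\PP(\hat U_0)$ and $\PP(\hat U_8)$ are pulled back by $q$, so they carry involutions covering $w\mapsto-w$. Use these to glue the bundle on $H$ to its mirror image on $\sigma(H)$. The result is a $\sigma$-equivariant mini-holomorphic $\PP^1$-bundle on $T\setminus\{\pm p_i\}$. By Lemma~\ref{distinct} it has a minimal singularity at each point of $S$. At a fixed point of $\sigma$ other than the $p_i$, the involution acts trivially on the fibre.

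Suppose that $p_i$ is a fixed point. Near $\hat w_i$, the adjacent slab of positive thickness differs from the boundary bundle by a single elementary modification. This modification is invariant under the involution, which fixes every line in the fibre of the boundary bundle. The bundles on the two sides of $p_i$ thus agree, and the singularity is removable. The involution acts on the new fibre by a half-turn. We mark the centre of the modification that leads back to the boundary bundle.

Every chain now gives an equivariant mini-holomorphic bundle on $T\setminus S$. We denote by $\cP_x$ the bundle obtained from the chain of $x$. These form a holomorphic family over $X$. Near each point of $S$ the family is locally trivial in $x$, since the modification is $\mathrm{diag}(w-w_0,1)$ in frames depending holomorphically on $x$. Fix a metric \eqref{metric}. As $X$ is connected, all the $\cP_x$, with invariant reductions to $SO(3)$ that are smooth on the Hopf lifts, are isomorphic to one symmetric bundle $\cP$.

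\begin{lem}\label{dictionary}
Every invariant mini-holomorphic structure on $\cP$ with minimal singularities comes from a chain. Equivariant isomorphisms preserving the marked points correspond to isomorphisms of chains modulo scalars.
\end{lem}

\begin{proof}
Fix a reference point $x_0\in X$. Over $H\setminus\{\pm p_i\}$, the bundle $\cP$ is the projectivization of the smooth vector bundle obtained by gluing the $\hat U_i$ for $x_0$. A second mini-holomorphic structure lifts uniquely to this vector bundle if we keep the structure on the determinant fixed.

On the slabs of positive thickness, the lift is pulled back from holomorphic bundles on $D$. Consecutive bundles differ at the points $\hat w_i$ by modifications which are projectively elementary and have the same effect on determinants as for $x_0$. They are therefore elementary, in the same direction as for $x_0$. Modifications at the same height occur at distinct points, and making them one at a time gives the bundles on the slabs of thickness zero.

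On the two boundary slices, the lift is invariant under the linear involutions of $\hat U_0(s)$ and $\hat U_8$, because its projectivization and determinant are. It remains to extend it over any $\pm\hat p_i$ on these slices. If $\hat p_i\in S$, extend across $-\hat w_i$ using the adjacent slab, and across $\hat w_i$ by symmetry. Since the singularity is minimal, the result again differs from the adjacent bundle by an elementary modification at $\hat w_i$. If $\hat p_i$ is fixed, modify the adjacent bundle at the marked point. The linear involutions then act on the fibres at the ramification points as they do for $x_0$, that is, trivially. So the boundary bundles descend to $\PP^1$, and we have a chain.

An isomorphism as in the statement gives isomorphisms of all the $\PP(\hat U_i)$, compatible with the modifications. The last of these descends to $\PP^1$, where it lifts to the vector bundles, uniquely up to scale. By compatibility, this lift respects all the $\hat U_i$. On $U_0(s)$ it commutes with the involutions up to a constant. Evaluating at a ramification point shows that the constant is $1$, so the lift descends to $W'$ as well. The converse is clear.
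\end{proof}

Write $\cM=\cM(T,S,\cP)$.

\begin{prop}\label{biholo}
Each $\cP_x$ is stable, and $\cG$ acts freely on the monopoles in $\cA$. The map $\iota:X\to(\cM,I_3)$ which sends $x$ to the monopole on $\cP_x$ is a biholomorphism.
\end{prop}

\begin{proof}
Let $\ell$ be a mini-holomorphic section of $\cP_x$. If $\ell$ is $\sigma$-invariant, it comes from a subchain, and $\deg\ell=2d(N)<0$ by \eqref{sum} and Proposition~\ref{classify}. Otherwise $\ell'=\sigma^*\ell$ differs from $\ell$ on every slice, and $\deg\ell'=\deg\ell$. The number of points where $\ell_t$ and $\ell'_t$ meet, counted with multiplicity, is $-\mu(\ell_t)-\mu(\ell'_t)$. By Lemma~\ref{distinct} there is a fixed point where the involution acts trivially. The two sections meet there, and hence along a segment in the $t$-direction. So again $\deg\ell<0$.

Theorem~\ref{KH} gives a monopole on $\cP_x$, which is symmetric by uniqueness. This defines $\iota$. Conversely, a monopole in $\cA$ comes from a chain by Lemma~\ref{dictionary}. That chain satisfies condition (3) of Proposition~\ref{classify} by Theorem~\ref{KH}(1), so it is the chain of a unique $x\in X$. The resulting isomorphism with $\cP_x$ preserves the reductions to $SO(3)$, again by uniqueness. Thus $\iota$ is bijective. The stabilizers are trivial by Lemma~\ref{dictionary} and Proposition~\ref{classify}, so Proposition~\ref{HK} applies.

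To prove regularity at $x_0$, trivialize the family of symmetric bundles smoothly near $x_0$, and use the reduction belonging to $\iota(x_0)$ for all nearby $x$. The Chern pairs give a smooth map $x\mapsto(A_x,\Phi_x)\in\cA$ solving the first two moment map equations. Consider the third equation for $e^{i\xi}\cdot(A_x,\Phi_x)$, with $\xi\in\mathrm{Lie}\,\cG$. Its linearization in $\xi$ at $(x_0,0)$ is $\pm\mathbf d^*\mathbf d$, which is invertible. The implicit function theorem gives solutions depending smoothly on $x$, and they represent $\iota(x)$ by uniqueness.

Since the family $\cP_x$ is holomorphic, the antiholomorphic derivative of these representatives is an infinitesimal complex gauge transformation. By Proposition~\ref{HK}, $\iota$ is holomorphic. Finally, a holomorphic bijection from a connected complex manifold to a complex manifold is a biholomorphism.
\end{proof}

\subsection{The $L^2$ metric}

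\begin{lem}\label{complete}
The $L^2$ metric on $\cM$ is complete.
\end{lem}

\begin{proof}
Fix $w\in D$ different from $-w$ and from all $\pm w_i$. On the smooth fibre $\rho^{-1}(q(w))$, choose a coordinate $y$ with $y(w)=0$ and $y(-w)=\infty$. There $u=k_1y+k_0+k_{-1}y^{-1}$, with $k_1k_{-1}\neq0$.

For the chain of $x$, the map $\kappa$ restricts on this fibre to a pencil of matrices $\kappa_0+y\kappa_1$. By construction, the holonomy of $\nabla_3-i\Phi$ around $(\R/\Z)\times\{w\}$ is the class of $G=\kappa_1^{-1}\kappa_0$ in $PGL(2,\C)$. The map $\kappa\tau:K_Y\to\cO_Y$ vanishes at $x$, so $\det\kappa$ cuts out the fibre of $u$ through $x$. The eigenvalues of $-G$ are therefore the two solutions $y$ of $u=u(x)$, and
\[
\frac{(\mathrm{tr}\,G)^2}{\det G}=\frac{(u(x)-k_0)^2}{k_1k_{-1}} .
\]
Since $A$ is unitary, it follows that $\log(1+|u(x)|)\leq C(1+\sup|\Phi|)$, where the supremum is over the circle.

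Let $O$ be a neighbourhood of the circle with closure in $T\setminus S$. Equation \eqref{bog} gives $d_A^*d_A\Phi=0$, so $|\Phi|^2$ is subharmonic. Hence
\[
\log(1+|u(x)|)\leq C\big(1+\|\Phi\|_{L^2(O)}\big).
\]
The function $\|\Phi\|_{L^2(O)}$ is gauge invariant and $1$-Lipschitz on $\cA$, so it is $1$-Lipschitz on $\cM$. Thus $u\circ\iota^{-1}$ is bounded on bounded subsets of $\cM$. Since $u$ is proper, these subsets are relatively compact.
\end{proof}

Let $\mathbf c\in H^4(X\times(T\setminus S),\R)$ be the characteristic class $c_2-\frac14c_1^2$ of the family of $\PP^1$-bundles $\cP_x$. For a constant one-form $\vartheta$ on $T$, choose a smooth function $g$ which vanishes on $S$ and satisfies $dg=\vartheta$ near $S$. Define
\[
\Theta(\vartheta)=\int_{T\setminus S}(\vartheta-dg)\wedge\mathbf c\in H^2(X).
\]
This is linear in $\vartheta$, and independent of $g$ and of the parameters $(\lambda,b,c)$.

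\begin{lem}\label{periods}
We have $[\iota^*\omega_j]=4\pi^2\Theta(dx_j)$ and $\Theta(dt)=2B|_X$.
\end{lem}

\begin{proof}
Use the local representatives from Proposition~\ref{biholo} and a partition of unity on $X$ to choose a connection on the family which restricts to the monopole connections. Its components along $X$ are smooth on the Hopf lifts. Let $\mathbf F$ be its curvature, so that $\mathbf c$ is represented by $-\langle\mathbf F\wedge\mathbf F\rangle/8\pi^2$.

For $v\in TX$, the pair $a_v=(v\lrcorner\,\mathbf F)|_T$, $\psi_v=\nabla_v\Phi$ solves the linearization of \eqref{bog} and represents $d\iota(v)$. Near $S$ we have $|a_v|+|\psi_v|=O(r^{-1/2})$ and $\mathbf F(v,v')=O(1)$. The same bounds hold for derivatives along $X$. They justify differentiating and integrating by parts below, with no boundary terms at $S$.

Define a one-form on $X$ by $\gamma_j(v)=\int_T\langle\Phi,(a_v)_j\rangle\,d\mathrm{vol}$. The Bianchi identity and an integration by parts give
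\[
d\gamma_j(v,v')=\int_T\Big(\langle\psi_v,(a_{v'})_j\rangle-\langle\psi_{v'},(a_v)_j\rangle+\langle\nabla_j\Phi,\mathbf F(v,v')\rangle\Big)\,d\mathrm{vol}.
\]
Also $\frac12\langle\mathbf F\wedge\mathbf F\rangle(v,v',\cdot,\cdot)=\langle\mathbf F(v,v'),F_A\rangle-\langle a_v\wedge a_{v'}\rangle$. Combining these with \eqref{bog} and \eqref{forms}, we obtain
\[
\iota^*\omega_j=d\gamma_j-\frac12\int_{T\setminus S}dx_j\wedge\langle\mathbf F\wedge\mathbf F\rangle .
\]

The integral of $\langle\mathbf F\wedge\mathbf F\rangle$ over a two-cycle in $X$ is a closed two-form on $T\setminus S$ of size $O(r^{-2})$. Its product with $dg$ integrates to zero, since $g=O(r)$. So the term $dg$ may be omitted when $\Theta$ is computed with this representative, and the first formula follows. For the second, Fubini's theorem and the symmetry under $\sigma$ give
\[
\Theta(dt)=2\sum_{i=0}^8(h_{i+1}-h_i)\,\delta(\hat{\mathbb U}_i)=f-2\sum_{i=1}^8\beta_i\epsilon_i,
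\]
by \eqref{sum} and Lemma~\ref{chern}. This equals $2B|_X$ by \eqref{B}, because $F$ restricts to zero on $X$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $X$ be an $ALH$ gravitational instanton. There exist a flat three-torus $T$, a $\sigma$-invariant set $S\subset T$ of at most sixteen points, and a symmetric bundle $\cP$ on $T\setminus S$ with the following property. The moduli space $\cM(T,S,\cP)$ is smooth and connected, and with its $L^2$ hyperK\"ahler structure it is triholomorphically isometric to $X$.
\end{thm}

\begin{proof}
A rotation of the Euclidean coordinates on $T$ rotates the triple \eqref{forms}, so it suffices to prove the theorem after a hyperK\"ahler rotation of $X$. By Theorem~\ref{cpt} we may assume that $X=Y\setminus D$. Let $(\omega,\Omega)$ be its hyperK\"ahler structure, and let $T$, $S$ and $\cP$ be as constructed above.

For every choice of $(\lambda,b,c)$ in \eqref{metric}, Proposition~\ref{biholo} and Lemma~\ref{complete} show that
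\[
\omega'=\iota^*\omega_3,\qquad\Omega'=\iota^*(\omega_1+i\omega_2)
\]
is a complete hyperK\"ahler structure on the complex surface $X$. By Lemma~\ref{periods},
\[
[\Omega']=4\pi^2c\,\Theta(dw),\qquad[\omega']=8\pi^2\lambda B|_X+\Re\big(4\pi^2b\,\Theta(dw)\big).
\]
Lemma~\ref{growth} shows that $\Omega'$ is a nonzero constant multiple of $\Omega$. Hence $4\pi^2\Theta(dw)=k[\Omega]$ for some $k\in\C^*$. Since $\Theta$ is independent of $(\lambda,b,c)$, so is $k$. With $a_0$ and $b_0$ as in \eqref{class}, choose
\[
\lambda=\frac{a_0}{8\pi^2},\qquad b=\frac{b_0}{k},\qquad c=\frac1k .
\]
Then $[\omega']=[\omega]$ and $[\Omega']=[\Omega]$. Theorem~\ref{unique} gives a biholomorphism $\Psi$ with $\Psi^*\omega'=\omega$ and $\Psi^*\Omega'=\Omega$, and $\iota\circ\Psi$ is the required isometry.
\end{proof}

\begin{rk}
A flat three-torus has six parameters and eight points on it have twenty-four. This accounts for the thirty moduli of $ALH$ metrics found in \cite{Hein, CC3}.
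\end{rk}

\begin{rk}
We have not treated the $ALH^*$ case. There the compactification of \cite{CJL} replaces $D$ by a cycle of rational curves, and the bundles $\cK_x$ still exist. The corresponding monopoles should live on $\R\times T^2$, and their moduli spaces require an additional analysis at the ends.
\end{rk}

\end{document}
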